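# Ancient Ricci flows inherit the rotational symmetry of their asymptotic cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $\kappa$-solution of any dimension with asymptotic soliton $\mathbb R^k\times S^m$ is $O(m+1)$-symmetric. It may be compact or noncompact, and need not be self-similar. As a consequence, every simply connected four-dimensional $\kappa$-solution other than $\mathbb{CP}^2$ is $O(3)$-symmetric. The main tool is a weighted estimate for the Lichnerowicz heat equation which holds on every $\kappa$-solution and requires no description of the regions of high curvature.

## 1. Introduction

A *$\kappa$-solution* is a complete, connected, nonflat ancient Ricci flow $(M^n,g(t))_{t\le0}$ which has bounded nonnegative curvature operator and is $\kappa$-noncollapsed on all scales.

### Previous results

Brendle classified the noncompact three-dimensional $\kappa$-solutions [Br20] and proved that the compact simply connected ones are rotationally symmetric [Br19]. Bamler–Kleiner [BK1] gave another proof of the symmetry, and Brendle–Daskalopoulos–Šešum [BDS] completed the classification.

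Brendle–Naff [BN] and Brendle–Daskalopoulos–Naff–Šešum [BDNS] extended these results to higher-dimensional flows that are uniformly PIC and weakly PIC2. Using their work, Hebbar [He] classified all $\kappa$-solutions with asymptotic soliton $\mathbb R\times S^{n-1}$.

For asymptotic solitons $\mathbb R^k\times S^m$ with $k\ge2$, the best results known to us are the following.

* Bamler–Lai [BL] showed that the leading deviation from the cylinder is linear or quadratic. In the linear case a $\kappa$-solution is $\mathbb R^{k-1}$ times the Bryant soliton. In the quadratic case they determine the asymptotics to every order in $1/\log|t|$ and construct symmetric examples, but leave the classification open.
* Fang [F1] proved $O(3)$-symmetry for four-dimensional noncollapsed *steady gradient solitons* with positive curvature operator. Deng [De] and Fang [F2] then classified these solitons.
* Compact examples have been constructed and analysed under symmetry assumptions [Has, BL, DDSZ].

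### New results

We work in a class larger than that of $\kappa$-solutions. Write $(\mathcal Rh)_{ij}=R_{ikjl}h^{kl}$, so that $\mathcal Rg=\mathrm{Ric}$. Call a complete connected ancient Ricci flow *admissible* if it has bounded curvature, is $\kappa$-noncollapsed on all scales for some $\kappa>0$, and satisfies the Harnack inequality
$$
\big(\Delta \mathrm{Ric}+2\mathcal R\,\mathrm{Ric}-\mathrm{Ric}^2-\tfrac12\nabla^2R\big)(w,w)+2\nabla_v\mathrm{Ric}(w,w)-2\nabla_w\mathrm{Ric}(v,w)+\mathrm{Rm}(v,w,v,w)\ge0 \tag{H}
$$
for all tangent vectors $v,w$.

Inequality (H) implies $\sec\ge0$ (scale $v$) and Hamilton's trace Harnack inequality (trace over $w$). It holds for ancient flows with bounded weakly PIC2 curvature [Br09], hence for $\kappa$-solutions. It also holds for steady solitons $\mathrm{Ric}=\nabla^2f$ with $\sec\ge0$, where the left side equals $\mathrm{Rm}(v-\nabla f,w,v-\nabla f,w)$.

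**Theorem A.** *Let $k\ge0$ and $m\ge2$. Let $(M,g(t))$ be a nonflat admissible flow whose asymptotic solitons, for some base point, are the round cylinder $\mathbb R^k\times S^m$. Then $O(m+1)$ acts effectively on $M$, by isometries of every $g(t)$, with principal orbit $S^m$. Near each principal orbit, $g(t)$ is a warped product $g_B(t)+\varphi^2g_{S^m}$ over a $k$-dimensional base.*

By uniqueness of cylindrical tangent flows, it is enough to assume that one asymptotic soliton is the cylinder (see [CMZ, CM, BL]). We do not use this fact.

In dimension four no asymptotic hypothesis is needed.

**Theorem B.** *A simply connected four-dimensional $\kappa$-solution either is the shrinking $\mathbb{CP}^2$ or admits an effective isometric $O(3)$-action with principal orbit $S^2$.*

Theorem A is new for $k\ge2$, apart from the cases listed above. In particular it covers the compact ovals, and steady solitons in all dimensions. Theorem B is the four-dimensional counterpart of the main theorem of [Br19]. It establishes the $O(3)$-symmetry predicted by Haslhofer's classification conjecture [Has]. We do not classify the symmetric solutions.

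### Method

From Brendle [Br20] we take three ideas: evolving approximate Killing fields by a heat equation, analysing the Lichnerowicz equation on the cylinder, and removing invariant errors by Lie brackets. The proofs in [Br19, Br20, BN] also identify the caps with the Bryant soliton. We replace that step by Proposition 4.1, which shows that errors far from the cylindrical region are harmless on any admissible flow.

Proposition 4.1 is reduced to a Liouville theorem by a blow-up, in the spirit of [BK2]. The Liouville theorem uses the fact that the Lichnerowicz equation preserves positivity when $\sec\ge0$, which was exploited in [Br14, BN]. The new ingredient is the moment estimate of Section 3.

## 2. Preliminaries

We use backward time $\tau=-t$, and write $g_\tau=g(-\tau)$ and $\Box=\partial_t-\Delta$. Second-order differential inequalities for Lipschitz functions are meant distributionally.

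**Reduced distance.** We use the following results of Perelman [P, §7 and §11.2]; see also [MT]. Their proofs use the curvature hypothesis only through $\mathrm{Ric}\ge0$, $|\mathrm{Rm}|\le CR$ and the trace Harnack inequality, so they apply to admissible flows [MZ].

The reduced distance $\ell\ge0$ from a point $(p,0)$ is locally Lipschitz, and there are points $q_\tau$ with $\ell(q_\tau,\tau)\le n/2$. Moreover
$$
|\nabla\ell|^2+R\le\frac{3\ell}{\tau},\qquad |\partial_\tau\ell|\le\frac{C\ell}{\tau},\qquad \Box\ell\ge\frac{\ell-n/2}{\tau}, \tag{2.1}
$$
$$
\ell(x,\tau)+\ell(x',\tau)+1\ge c\,d_\tau(x,x')^2/\tau. \tag{2.2}
$$

Suppose that the flow is nonflat and $\tau_i\to\infty$. Then a subsequence of $(M,\tau_i^{-1}g_{\tau_i\tau},q_{\tau_i})$ converges smoothly, for $\tau\in(0,\infty)$, to a gradient shrinking soliton with $R>0$. This is an *asymptotic soliton*. The functions $\ell(\cdot,\tau_i\tau)$ converge locally uniformly to its normalized potential, and its Gaussian density is the limit of the reduced volume.

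**Isometries and products.** For a complete Ricci flow of bounded curvature, the isometry group does not depend on time [CZ, K1]. The time slices after the initial time are real analytic [K2]. The de Rham decomposition of the universal cover does not depend on time [K3].

The universal cover of an admissible flow is admissible, and so are its de Rham factors. Only the noncollapsing of the factors needs comment. By (2.1) and [P, §7.3], noncollapsing is equivalent to a uniform positive lower bound for reduced volumes. Reduced volume is multiplicative on products and at most $1$, so such a bound passes to the factors.

**Vector fields.** Suppose that
$$
\partial_tV=\Delta V+\mathrm{Ric}(V), \tag{2.3}
$$
and put $h=\mathcal L_Vg$. By [Br20],
$$
\Box|V|\le0,\qquad \partial_tV=\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h, \tag{2.4}
$$
and $h$ solves the Lichnerowicz heat equation
$$
D_th=\Delta h+2\mathcal Rh. \tag{2.5}
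$$
Here $D_t$ is the time derivative in Uhlenbeck's evolving orthonormal frames. The Ricci tensor also solves (2.5).

## 3. A Liouville theorem

Let $\mathcal K$ be the class of $n$-dimensional admissible flows, possibly flat, with noncollapsing constant $\kappa$ and $R\le3$. This class is compact under pointed smooth convergence. It is also preserved by restricting to earlier times and shifting time.

### 3.1. The Feynman–Kac process

Fix a flow in $\mathcal K$ and a point $x$. Let $X_\sigma$ be Brownian motion run backward in time from $(x,0)$, with generator $\Delta_{g_\sigma}$. We read tensors at $(X_\sigma,\sigma)$ in its horizontal orthonormal frame [ACT, HN]. For a smooth tensor $S$, Itô's formula is
$$
dS=(\Delta S-D_tS)\,d\sigma+\sqrt2\,\nabla_iS\,dB^i, \tag{3.1}
$$
where $B$ is a standard Brownian motion in $\mathbb R^n$.

Given a symmetric matrix $P_0\ge0$ of trace $1$, solve $P'=2\mathcal RP$ along the path. Since $\sec\ge0$, the operator $\mathcal R$ preserves nonnegative matrices. By Picard iteration, $P_\sigma$ is nonnegative and nondecreasing. Since $\mathcal R$ is self-adjoint, (3.1) shows that $\langle P_\sigma,h\rangle$ is a local martingale for every solution $h$ of (2.5).

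Put
$$
Z_\sigma=\operatorname{tr}P_\sigma,\qquad Y_\sigma=\langle P_\sigma,\mathrm{Ric}\rangle,\qquad \rho_\sigma=Y_\sigma/Z_\sigma\in[0,3].
$$
Then $Z'=2Y=2\rho Z$. Hence $Z_\sigma\le e^{6\sigma}$, the process $Y$ is a martingale, and
$$
\mathbb E Z_\sigma=1+2\sigma\rho_0. \tag{3.2}
$$
Also $d\rho=Z^{-1}dY-2\rho^2d\sigma$. Thus $\rho$ is a nonnegative supermartingale and $(\mathbb E\rho)'\le-2(\mathbb E\rho)^2$, so $\mathbb E\rho_\sigma\le1/(2\sigma)$. The maximal inequality gives
$$
\mathbb P\Big(\sup_{\sigma\ge T_0}\rho_\sigma\ge\delta\Big)\le\frac1{2\delta T_0}. \tag{3.3}
$$

We use the strong Markov property in the following form. After a stopping time $S$, the process $(X_{S+\sigma},P_{S+\sigma}/Z_S)$ is again a process of this kind, on a flow in $\mathcal K$.

**Lemma 3.1.** *On a nonflat admissible flow, $\int_0^\infty R(X_\sigma,\sigma)\,d\sigma=\infty$ almost surely.*

*Proof.* Base $\ell$ at $(x,0)$. By (2.1), $\sigma\ell+\frac n2(\sigma_1-\sigma)$ is a nonnegative supersolution of the heat equation for $\sigma\le\sigma_1$. Since $\sigma\ell\le C(d_0(x,\cdot)^2+\sigma^2)$ for small $\sigma$, it follows that $\mathbb E\,\ell(X_{\sigma_1},\sigma_1)\le n/2$.

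For each $L$ there is $c_L>0$ such that $R\ge c_L/\sigma$ on $\{\ell(\cdot,\sigma)\le L\}$ for all large $\sigma$. This follows from (2.2), since every asymptotic soliton has $R>0$.

Suppose that the event $E=\{\int R\le K\}$ has positive probability. Choose $L$ with $n/(2L)\le\mathbb P(E)/2$. Then $\mathbb E[1_ER(X_\sigma,\sigma)]\ge c_L\mathbb P(E)/(2\sigma)$ for large $\sigma$. Integrating in $\sigma$ gives a contradiction. ∎

**Lemma 3.2.** *If $\rho_0>0$, then $Z_\sigma\to\infty$ almost surely.*

*Proof.* Pass to the universal cover. The diagonal blocks of $P$ corresponding to the de Rham factors evolve separately, and $P_0$ has a nonzero block on some nonflat factor. So we may assume that the flow is simply connected, irreducible and nonflat.

The range of $P_\sigma$ is nondecreasing, hence eventually constant. Fix an integer $j$. Let $D\ne0$ be the range of $P_j$, and let $\pi$ be the orthogonal projection onto $D$. It suffices to work on the event that $P_\sigma$ has range $D$ for all $\sigma\ge j$.

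On this event, for $\sigma\ge j$, the form $\mathcal RP_\sigma=\frac12P'_\sigma$ vanishes on $D^\perp$. Therefore $\mathrm{Rm}(u,w,u,w)=0$ for $u\in D^\perp$ and $w\in D$. The forms $\mathrm{Rm}(\cdot,w,\cdot,w)$ and $\mathrm{Rm}(\cdot,u,\cdot,u)$ are nonnegative, so $u$ is in the kernel of the first and $w$ is in the kernel of the second. Tracing over a basis adapted to $D\oplus D^\perp$ gives $\mathrm{Ric}(u,w)=0$. Thus $[\mathrm{Ric},\pi]=0$ along the path for $\sigma\ge j$.

A continuous semimartingale has zero quadratic variation, almost surely, on the event that it vanishes identically. By (3.1) and induction on $l$,
$$
[\nabla_{i_1}\cdots\nabla_{i_l}\mathrm{Ric},\pi]=0\qquad\text{for all } l\ge0 \text{ and }\sigma\ge j.
$$

Fix $\sigma\ge j$. By analyticity of $g_\sigma$, the span of all the endomorphisms $\nabla_{i_1}\cdots\nabla_{i_l}\mathrm{Ric}$ is invariant under parallel transport. Hence $\mathrm{Ric}$ commutes with $a\pi a^{-1}$ for every $a$ in the holonomy group at $X_\sigma$. This group is compact, connected and irreducible.

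Let $\Pi$ be a spectral projection of $\mathrm{Ric}$. Then $\operatorname{tr}(a\pi a^{-1}\Pi)$ is an integer depending continuously on $a$, so it is constant. By irreducibility, the average of $a\pi a^{-1}$ over the group is $\frac{\dim D}{n}\,\mathrm{Id}$. Consequently $\langle\pi,\mathrm{Ric}\rangle=\frac{\dim D}{n}R$.

Finally, $P_\sigma\ge P_j\ge c\pi$ for a random $c>0$. So $Z'\ge2cR/n$, and Lemma 3.1 applies. ∎

### 3.2. The moment estimate

By Lemma 3.2, mass which leaves the set $\{\rho\ge\delta\}$ is later amplified by an arbitrarily large factor. By (3.2), the total mass grows only linearly. So on average little mass can lie in that set. This is the idea behind the next result.

**Proposition 3.3.** *For every $\delta>0$ there is $q_0=q_0(n,\kappa,\delta)>0$ with the following property. For $0<q\le q_0$, all flows in $\mathcal K$ and all initial data,*
$$
\mathbb E Z_\sigma^{1+q}\le C(n,\kappa,\delta,q)\,e^{8\delta q\sigma}.
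$$

*Proof.* Put $T_0=2/\delta$ and $Q=234\,T_0/\delta^2$.

*Step 1. There is $T\ge1$ such that $\mathbb P(Z_T>Q)\ge\frac34$ whenever $\rho_0\ge\delta$.*

Otherwise take counterexamples with $T_i\to\infty$, and pass to a limit of the pointed flows and of the initial data. By Lemma 3.2, the limit satisfies $\mathbb P(Z_T>Q)>\frac34$ for some $T$. The coefficients of the stochastic differential equations converge locally smoothly, and the limiting process does not explode. So the variables $Z_T$ converge in law, and the same strict inequality holds for large $i$. Since $Z$ is nondecreasing, this is a contradiction.

*Step 2. For all initial data,*
$$
I:=\mathbb E\int_0^TZ_\sigma1_{\{\rho_\sigma\ge\delta\}}\,d\sigma\le\frac{26\,T_0T}{Q}.
$$

Let $E_\sigma$ be the event that $\rho_\sigma\ge\delta$ and $\rho_s<\delta$ for all $s\ge\sigma+T_0$. Condition on the past at time $\sigma$, and suppose that $\rho_\sigma\ge\delta$. By (3.3) and Step 1, with probability at least $\frac12$ both $E_\sigma$ and $Z_{\sigma+T}>QZ_\sigma$ occur. So for $\sigma\le T$,
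$$
\mathbb E[Z_{2T}1_{E_\sigma}]\ge\tfrac Q2\,\mathbb E[Z_\sigma1_{\{\rho_\sigma\ge\delta\}}].
$$
For each path, the set of $\sigma$ for which $E_\sigma$ occurs has diameter at most $T_0$. Integrating and using (3.2), we get
$$
\tfrac Q2I\le T_0\,\mathbb EZ_{2T}\le T_0(1+12T)\le13\,T_0T.
$$

*Step 3. For all initial data, $\mathbb E\int_0^T\rho_\sigma Y_\sigma\,d\sigma\le2\delta T\rho_0$.*

Let $S$ be the first time at which $\rho\ge\delta$. Then
$$
\mathbb E[Z_S1_{\{S\le T\}}]\le\delta^{-1}\mathbb EY_{S\wedge T}=\rho_0/\delta.
$$
Applying Step 2 after time $S$ gives $I\le26\,T_0T\rho_0/(\delta Q)=\delta T\rho_0/9$. The claim now follows from $\rho Y\le\delta Y+9Z1_{\{\rho\ge\delta\}}$.

*Step 4.* Choose $q_0$ with $e^{6q_0T}\le2$, and put $U=Z^qY$. Then $dU=Z^qdY+2qZ^q\rho Y\,d\sigma$. So $U$ is a submartingale, and Step 3 gives
$$
\mathbb EU_T\le(1+8\delta qT)\,U_0.
$$
By the Markov property, $\mathbb EU_{jT}\le e^{8\delta qjT}\rho_0$ for every integer $j\geq 0$. Hence $\mathbb EU_\sigma\le3e^{8\delta q(\sigma+T)}$ for all $\sigma$. Integrating $(Z^{1+q})'=2(1+q)U$ finishes the proof. ∎

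**Theorem 3.4.** *There is $\gamma=\gamma(n,\kappa)\in(0,\frac1{24}]$ with the following property. On a flow in $\mathcal K$, let $\beta$ be a locally Lipschitz function on spacetime with*
$$
|\nabla\beta|^2\le3,\qquad\Box\beta\ge\tfrac12.
$$
*If $h$ is an ancient solution of (2.5) and $|h|\le e^{a\beta}$ for some $a\in(0,\gamma]$, then $h=0$.*

*Proof.* We have $\Box e^{\beta/12}\ge(\frac1{24}-\frac3{144})e^{\beta/12}=\frac1{48}e^{\beta/12}$. Therefore
$$
\mathbb E\,e^{\beta(X_\sigma,\sigma)/12}\le e^{-\sigma/48}e^{\beta(x,0)/12}.
$$

Take $\delta=1/800$. Put $\theta=12a$ and $q=\theta/(1-\theta)$, and choose $\gamma$ so small that $q\le q_0$.

On compact time intervals, $h$ grows at most exponentially in the distance, and the maximal displacement of $X$ has Gaussian tails. So $\langle P,h\rangle$ is a martingale. Hölder's inequality and Proposition 3.3 give
$$
|\langle P_0,h(x,0)\rangle|\le\mathbb E[Z_\sigma e^{a\beta}]\le(\mathbb EZ_\sigma^{1+q})^{1-\theta}(\mathbb Ee^{\beta/12})^\theta\le Ce^{\theta\sigma/100-\theta\sigma/48}.
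$$
Let $\sigma\to\infty$. Since $x$ and $P_0$ are arbitrary, $h$ vanishes at time $0$. The same argument applies at every earlier time. ∎

## 4. The weighted estimate

From now on, fix an admissible flow $(M,g)$, a reduced distance $\ell$, and the constant $\gamma$ of Theorem 3.4. Constants $C$ may depend on the flow. Dependence on a time ratio $\Lambda$ is always written as $C(\Lambda)$.

**Proposition 4.1.** *Let $\Lambda>1$ and $s>0$. Let $h$ be a bounded solution of (2.5) for $\tau\in[s/\Lambda,s]$, with $|h|\le e^{\gamma\ell}$ at $\tau=s$. Then*
$$
|h|\le C(\Lambda)\exp\big(\gamma\sqrt{\tau/s}\;\ell\big),
$$
*where $C(\Lambda)$ does not depend on $s$. The same holds for bounded solutions of (2.3).*

*Proof.* For $A\ge n$ put
$$
a(\tau)=\gamma\sqrt{\tau/s},\qquad b=a\ell+A\log(s/\tau),\qquad\lambda=(\ell+A)/\tau.
$$
For $\tau\le2s$, (2.1) gives
$$
R\le3\lambda,\qquad|\nabla b|^2\le3a^2\lambda,\qquad|\partial_\tau b|\le C\lambda,\qquad\Box b\ge\frac{a(\ell-n)}{2\tau}+\frac A\tau\ge\frac{a\lambda}2, \tag{4.1}
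$$
$$
|\nabla\log\lambda|^2\le3\lambda/A^2,\qquad|\partial_\tau\log\lambda|\le C\lambda/A. \tag{4.2}
$$
In particular $\Box e^b\ge0$. The statement for vector fields follows from (2.4) and the maximum principle.

For $h$, it suffices to find $A=A(\Lambda)$ such that $\sup|h|e^{-b}\le A\sup_{\tau=s}|h|e^{-b}$ always holds. Suppose that this fails for every integer $A=i\geq n$. We obtain $s_i$ and $h_i$ with
$$
\sup|h_i|e^{-b_i}=1,\qquad\sup_{\tau=s_i}|h_i|e^{-b_i}\le1/i.
$$
Choose $(x_i,\tau_i)$ with $|h_i|e^{-b_i}\ge\frac12$, and let $\lambda_i=\lambda(x_i,\tau_i)$. Note that $\lambda_i\tau_i\ge i$.

Rescale the flow by $\lambda_i$ and move $\tau_i$ to $0$. By (4.2), $\lambda/\lambda_i\to1$ uniformly on backward parabolic neighbourhoods of bounded size. By (4.1) and noncollapsing, along a subsequence:

* the flows converge to a flow in $\mathcal K$;
* $a$ converges locally uniformly to a constant $a_*\in[\gamma\Lambda^{-1/2},\gamma]$;
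* $\tilde b_i=b_i-b_i(x_i,\tau_i)$ converges locally uniformly to $a_*\beta$, where $|\nabla\beta|^2\le3$ and $\Box\beta\ge\frac12$.

Multiplying $h_i$ by constants, we get solutions $\tilde h_i$ on the rescaled flows with $|\tilde h_i|\le e^{\tilde b_i}$ and $|\tilde h_i|(x_i,0)\ge\frac12$. At their initial backward time $T_i=\lambda_i(s_i-\tau_i)$, they satisfy $|\tilde h_i|\le e^{\tilde b_i}/i$.

Suppose that $T_i\to\infty$ along a subsequence. Interior estimates then give a nonzero ancient limit with $|\tilde h|\le e^{a_*\beta}$. This contradicts Theorem 3.4.

Suppose instead that $T_i$ is bounded. Fix $r\ge1$. For large $i$, on the ball of radius $r$ about $x_i$, we have $\Box|\tilde h_i|\le C|\tilde h_i|$ and $|\tilde h_i|\le e^{Cr}$, with $C$ independent of $r$. The initial data tend to zero on this ball. Brownian motion leaves the ball before time $T_i$ with probability at most $Ce^{-r^2/C}$. Hence $\frac12\le o(1)+Ce^{Cr-r^2/C}$, which is false for large $r$. ∎

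Now let $\Lambda\ge100$, and rescale so that $s=\Lambda$. Consider the backward parabolic ball at $(x,1)$ of radius $r=(1+\ell(x,1))^{-1/2}$. By (2.1), on this ball the curvature is at most $Cr^{-2}$ and $\ell$ varies by at most $C$. Also $\sqrt{\tau/s}\le1/7$ there. So in the setting of Proposition 4.1, interior estimates give
$$
|h|+|\nabla h|\le C(\Lambda)e^{\gamma\ell/4}\qquad\text{at }\tau=1. \tag{4.3}
$$
The same holds for vector fields.

## 5. The Lichnerowicz equation on the cylinder

On $\mathbb R^k\times S^m$ we use coordinates $(z,y)$, with $y\in S^m\subset\mathbb R^{m+1}$. Put
$$
\alpha=\frac1{2(m-1)},\qquad\bar g_\tau=|dz|^2+\frac\tau\alpha\,g_{S^m},\qquad\bar\ell=\frac{|z|^2}{4\tau}+\frac m2.
$$
The next lemma is a weighted version, for all $k$, of the corresponding results in [Br20, BN].

**Lemma 5.1.** *Let $\Lambda\ge100$. Let $h$ solve (2.5) on the cylinder for $\tau\in[1,\Lambda/2]$. Suppose that $|h|e^{-\gamma\bar\ell}$ is bounded, and is at most $1$ at $\tau=\Lambda/2$. Then at $\tau=1$ there is a decomposition, linear in $h$,*
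$$
h=h^0+\mathcal L_\xi\bar g+h^1.
$$
*Here $h^0$ is $O(m+1)$-invariant, $\xi$ is a vector field on $S^m$ independent of $z$, and*
$$
|h^1|+|\nabla h^1|\le C\Lambda^{-\alpha}e^{\gamma\bar\ell/4},\qquad\|\xi\|_{C^2}\le C(\Lambda).
$$

*Proof.* In evolving frames the equation is $\partial_th=\Delta_zh+\tau^{-1}\mathcal Ah$. Here $\mathcal A=\alpha(\Delta_{S^m}+2\mathcal R_{S^m})$ is a self-adjoint elliptic operator on $\mathrm{Sym}^2(\mathbb R^k\oplus TS^m)$ over the unit sphere. By Tychonoff uniqueness,
$$
h(1)=(\Lambda/2)^{\mathcal A}u,\qquad u=e^{(\Lambda/2-1)\Delta_z}h(\Lambda/2).
$$
Since $|h(\Lambda/2)|\le Ce^{\gamma|z|^2/(2\Lambda)}$ and $\gamma\le\frac1{24}$, the Euclidean heat kernel gives
$$
|u|+\Lambda^{1/2}|\partial_zu|\le Ce^{\gamma|z|^2/\Lambda}. \tag{5.1}
$$

The operator $\mathcal A$ preserves each of the following types of tensor.

| Type | Eigenvalues of $\mathcal A$ |
|---|---|
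| $\psi\,dz^adz^b$, with $\psi$ a spherical harmonic of degree $j$ | $-\alpha j(j+m-1)$ |
| $dz^a$ times a $1$-form on $S^m$ | $\le-\alpha$ |
| trace-free tensors on $S^m$ | $\le-2\alpha$ |
| $\psi\,g_{S^m}$, with $\psi$ of degree $j$ | $1-\alpha j(j+m-1)$ |

For the second row, the Hodge Laplacian on $1$-forms is at least $m$, so $-\Delta_{S^m}\ge1$ by Bochner's formula. For the third row, $\mathcal R_{S^m}=-1$ on trace-free tensors.

The modes with $j=0$ are invariant, and they make up $h^0$. The modes $y_ag_{S^m}$ have eigenvalue $\frac12-\alpha$. On the orthogonal complement of all these modes, $\mathcal A\le-\alpha$. There $(\Lambda/2)^{\mathcal A}$ has norm at most $C\Lambda^{-\alpha}$ from $L^\infty(S^m)$ to $C^1(S^m)$. By (5.1), this part of $h(1)$ satisfies the bound required of $h^1$.

The remaining part is $\sum_ac_a(z)y_ag_{S^m}$. By (5.1), $|c_a(0)|\le C(\Lambda)$ and $|\partial_zc_a|\le C\Lambda^{-\alpha}e^{\gamma|z|^2/\Lambda}$. So the terms $(c_a(z)-c_a(0))y_ag_{S^m}$ can be included in $h^1$. The terms $c_a(0)y_ag_{S^m}$ give $\mathcal L_\xi\bar g$, because $\mathcal L_{\nabla y_a}g_{S^m}=-2y_ag_{S^m}$. ∎

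## 6. Construction of Killing fields

Assume the hypotheses of Theorem A. For large $\tau$ there are embeddings $F_\tau:\{|z|<r(\tau)\}\to M$, with $r(\tau)\to\infty$, such that
$$
\tau^{-1}F_\tau^*g_{\sigma\tau}\to\bar g_\sigma,\qquad\ell(F_\tau(\cdot),\sigma\tau)\to\bar\ell(\cdot,\sigma)\qquad\text{as }\tau\to\infty.
$$
On compact subsets of $\mathbb R^k\times S^m\times(0,\infty)$, the first convergence is smooth and the second is uniform. By (2.2):

$(*)$ For each $L$ there is a compact subset of the cylinder whose image under $F_\tau$ contains $\{\ell(\cdot,\tau)\le L\}$ for all large $\tau$.

The Killing algebra of the cylinder is $\mathfrak s\oplus\mathfrak e$. Here $\mathfrak s=\mathfrak{so}(m+1)$, and $\mathfrak e$ is the Killing algebra of $\mathbb R^k$. Give $\mathfrak s$ an $O(m+1)$-invariant inner product, scaled so that unit elements have $\bar g_1$-length at most $1$ everywhere. For an orthonormal basis $K_a$, there is $c_m>0$ with
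$$
\sum_a[K_a,[K_a,K]]=-c_mK\qquad\text{for all }K\in\mathfrak s. \tag{6.1}
$$
Let $\Omega=\{|z|\le1\}$.

**Definition.** A *$(\tau,\varepsilon,\eta)$-system* is a linear map $V$ from $\mathfrak s$ to the smooth vector fields on $M$ that are bounded with all their derivatives, such that at time $\tau$, for every unit $K\in\mathfrak s$:

* (a) $|V(K)|\le2\sqrt\tau\,e^{\gamma\ell}$ on $M$;
* (b) $|\mathcal L_{V(K)}g|\le\varepsilon e^{\gamma\ell}$ on $M$;
* (c) $|F_\tau^*V(K)-K|_{\bar g_1}\le\eta$ on $\Omega$.

**Proposition 6.1.** *There are $\Lambda\ge100$ and $\eta_0>0$ such that for every $\eta\in(0,\eta_0]$ there are $\varepsilon_0,\tau_0>0$ with the following property. If $\tau\ge\tau_0$, $0<\varepsilon\le\varepsilon_0$, and a $(\Lambda\tau,\varepsilon,\eta)$-system exists, then a $(\tau,\varepsilon/2,\eta)$-system exists.*

*Proof.* We will choose $\Lambda$ large and then $\eta_0$ small. Let $V_i$ be $(\Lambda\tau_i,\varepsilon_i,\eta)$-systems with $\tau_i\to\infty$ and $\varepsilon_i\to0$. It suffices to construct $(\tau_i,\varepsilon_i/2,\eta)$-systems along a subsequence. Rescale so that $\tau_i$ becomes $1$. All limits are taken along subsequences, in the charts $F_{\tau_i}$. All estimates are for unit $K$.

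*Step 1: evolution.* Evolve $V_i(K)$ by (2.3) from $\tau=\Lambda$ to $\tau=1$. The solutions remain bounded with all derivatives. Put $h_i=\varepsilon_i^{-1}\mathcal L_{V_i}g$. By Proposition 4.1, $|V_i|+|h_i|\le C(\Lambda)e^{\gamma\ell}$ throughout. By (4.3),
$$
|V_i|+|\nabla V_i|+|h_i|+|\nabla h_i|\le C(\Lambda)e^{\gamma\ell/4}\qquad\text{at }\tau=1. \tag{6.2}
$$
Thus $V_i\to V_\infty$ and $h_i\to h$ locally smoothly for $\tau\in[1,\Lambda)$.

By (2.4) and interior estimates, $|\partial_tV_i|=O(\varepsilon_i(\Lambda-\tau)^{-1/2})$ on each compact subset of the cylinder. So $V_i\to V_\infty$ locally uniformly up to $\tau=\Lambda$, and $V_\infty(K)$ is a time-independent Killing field. Write $V_\infty=V^{\mathfrak s}+V^{\mathfrak e}$ according to the splitting $\mathfrak s\oplus\mathfrak e$.

The transition maps $F_{\Lambda\tau_i}^{-1}\circ F_{\tau_i}$ converge to an isometry from $\bar g_\Lambda$ to $\Lambda\bar g_1$ which carries $\bar\ell(\cdot,\Lambda)$ to $\bar\ell(\cdot,1)$. Such a map has the form $(z,y)\mapsto(\Lambda^{-1/2}O_1z,O_2y)$ with $O_1,O_2$ orthogonal. So (c) shows that $|V^{\mathfrak e}|\le C(\Lambda)\eta$, and that $V^{\mathfrak s}$ is within $C(\Lambda)\eta$ of an isometry of $\mathfrak s$.

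For small $\eta$ we therefore have $|(V^{\mathfrak s})^{-1}|\le2$. Replace $V_i$ by $V_i\circ(V^{\mathfrak s})^{-1}$. This changes the bounds by a factor of at most $2$, and now
$$
V_\infty(K)=K+V^{\mathfrak e}(K),\qquad|V^{\mathfrak e}|\le C(\Lambda)\eta.
$$

*Step 2: removing the Lie derivative.* Proposition 4.1 with time ratio $2$ gives $|h|\le Ce^{\gamma\bar\ell}$ at $\tau=\Lambda/2$, with $C$ independent of $\Lambda$. From now on we work at $\tau=1$. Lemma 5.1 gives $h=h^0+\mathcal L_\xi\bar g+h^1$, with each term linear in $K$.

Put $W_i=V_i-\varepsilon_i\chi_i\xi$. Here $\chi_i(z)$ are cutoff functions with uniformly bounded derivatives, equal to $1$ on sets exhausting the cylinder. We let their supports grow so slowly that the metrics are $C^3$-close to $\bar g_1$ there. Then (6.2) also holds for $W_i$ and $\varepsilon_i^{-1}\mathcal L_{W_i}g$, and locally smoothly
$$
W_i\to V_\infty,\qquad\varepsilon_i^{-1}\mathcal L_{W_i}g\to\hat h:=h^0+h^1.
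$$

*Step 3: removing the invariant part.* Define
$$
\tilde V_i(K)=-c_m^{-1}\sum_a\big[W_i(K_a),W_i([K_a,K])\big].
$$
Recall that $\mathcal L_{[U,W]}g=\mathcal L_U\mathcal L_Wg-\mathcal L_W\mathcal L_Ug$. So (6.2) gives
$$
|\tilde V_i|+\varepsilon_i^{-1}|\mathcal L_{\tilde V_i}g|\le C(\Lambda)e^{\gamma\ell/2}\qquad\text{on }M. \tag{6.3}
$$

Since $\mathfrak s$ commutes with $\mathfrak e$, identity (6.1) gives
$$
\big|\lim\tilde V_i(K)-K\big|\le C(\Lambda)\eta^2(1+|z|). \tag{6.4}
$$

The limit of $\varepsilon_i^{-1}\mathcal L_{\tilde V_i(K)}g$ is a sum of terms $\mathcal L_{K'+V^{\mathfrak e}(K')}\hat h(K'')$, where $K',K''\in\mathfrak s$ have bounded norm. Since $\mathcal L_{K'}h^0=0$, Lemma 5.1 and (6.2) give
$$
\big|\lim\varepsilon_i^{-1}\mathcal L_{\tilde V_i(K)}g\big|\le\big(C\Lambda^{-\alpha}+C(\Lambda)\eta\big)e^{\gamma\bar\ell}. \tag{6.5}
$$

*Step 4: choice of constants.* Choose $\Lambda$ so that $C\Lambda^{-\alpha}\le\frac18$ in (6.5). Then choose $\eta_0$ so that, for $\eta\le\eta_0$:

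* the right side of (6.5) is at most $\frac14e^{\gamma\bar\ell}$;
* the right side of (6.4) is at most $\frac12e^{\gamma\bar\ell}$ everywhere, and at most $\eta/2$ on $\Omega$.

Then $\tilde V_i$ satisfies (c) for large $i$. By (6.3), there is $L=L(\Lambda)$ such that (a) holds, and (b) holds with $\varepsilon_i/2$, wherever $\ell\ge L$. On $\{\ell\le L\}$ they hold for large $i$ by $(*)$, (6.4) and (6.5). ∎

Let $\mathfrak g$ be the Killing algebra of the flow. It does not depend on time.

**Corollary 6.2.** *For every $\eta\in(0,\eta_0]$ and every $\tau\ge\tau_0(\eta)$, there is a linear map $V:\mathfrak s\to\mathfrak g$ satisfying (c).*

*Proof.* Let $\chi(z)\in[0,1]$ be a cutoff function equal to $1$ for $|z|\le r$ and to $0$ for $|z|\ge r+1$, with $|\nabla\chi|\le2$. Then $\mathcal L_{\chi K}\bar g_1$ vanishes for $|z|\le r$ and is bounded independently of $r$. Fix $r$ so large that $|\mathcal L_{\chi K}\bar g_1|\le\frac12\varepsilon_0e^{\gamma\bar\ell}$. For all large $s$, the map $K\mapsto(F_s)_*(\chi K)$ is an $(s,\varepsilon_0,\eta)$-system.

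Take $s=\Lambda^j\tau$ and apply Proposition 6.1 $j$ times. This gives $(\tau,2^{-j}\varepsilon_0,\eta)$-systems for all large $j$. By (a), a subsequence converges weak-$*$ in $L^\infty_{\rm loc}$. The limit satisfies (c). By (b), it satisfies the Killing equation distributionally, so it is smooth by elliptic regularity. ∎

## 7. Proof of Theorem A

*Step 1: a subalgebra $\mathfrak{so}(m+1)\subset\mathfrak g$.* Take $\tau_i\to\infty$, and choose bases of $F_{\tau_i}^*\mathfrak g$ which are orthonormal in $L^2(\Omega,\bar g_1)$. Killing fields satisfy $\nabla^2V=\mathrm{Rm}*V$. So a subsequence of these bases converges locally smoothly to a basis of a Lie algebra $E$ of Killing fields on the cylinder. By Corollary 6.2 with $\eta\to0$, we have $\mathfrak s\subset E$.

The bases identify $\mathfrak g$ with $(E,\mu_i)$, where the Lie brackets $\mu_i$ converge to the bracket $\mu$ of $E$. We claim that there are homomorphisms $\phi_i:\mathfrak s\to(E,\mu_i)$ converging to the inclusion $\iota$. This is the stability of semisimple subalgebras (compare [PR]), and we recall the proof.

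For a linear map $\phi$ near $\iota$, put
$$
D_\phi(K,K')=\mu_i(\phi K,\phi K')-\phi[K,K'],\qquad\omega=|\phi-\iota|+|\mu_i-\mu|.
$$
Then $|D_\phi|\le C\omega$. Let $d$ be the Chevalley–Eilenberg differential of $\mathfrak s$ with coefficients in $E$. The Jacobi identities give $|dD_\phi|\le C\omega|D_\phi|$.

By Whitehead's lemma, $H^2(\mathfrak s,E)=0$. So there is a linear map $H$ with $|D-dHD|\le C|dD|$ for all $2$-cochains $D$. Hence $\phi'=\phi-HD_\phi$ satisfies $|D_{\phi'}|\le C\omega|D_\phi|$. For large $i$, this iteration, started at $\iota$, converges geometrically to a homomorphism within $C|\mu_i-\mu|$ of $\iota$.

*Step 2: local form of the action.* Killing fields on $M$ are complete, so $\phi_i$ integrates to an isometric action of $G=\mathrm{Spin}(m+1)$. The exponential map sends a bounded set onto $G$. So in the charts, these actions converge locally smoothly to the standard action on the cylinder.

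Let $J$ be the inclusion of the cylinder in $\mathbb R^k\times\mathbb R^{m+1}$, on which $G$ acts linearly. On the union of the orbits meeting $\{|z|<2\}$, consider the map
$$
x\mapsto\int_Ga^{-1}J(a\cdot x)\,da,
$$
followed by radial projection to the cylinder. These maps are equivariant and converge smoothly to the identity. Fix $i$ large. We obtain an equivariant diffeomorphism from an invariant open set $U\subset M$ onto $\{|z|<1\}\times S^m$.

Since $m\ge2$, the isotropy group $SO(m)$ fixes no nonzero vector in $\mathbb R^m$, and preserves only one quadratic form up to scale. So on $U$ every $g(t)$ has the form $g_B(t)+\varphi^2g_{S^m}$. In particular, all of $O(m+1)$ acts isometrically on $U$.

*Step 3: $M$ is simply connected.* Let $\psi$ be a deck transformation of the universal cover, and let $\tilde p$ be a lift of the base point. Let $\tilde\ell$ and $\tilde\ell'$ be the reduced distances from $\tilde p$ and $\psi\tilde p$. For large $\tau$, choose $\tilde q$ with $\tilde\ell(\tilde q,\tau)\le n/2$. Let $c$ be a minimizing $\mathcal L$-geodesic from $\tilde p$ to $(\tilde q,\tau)$. Its $\mathcal L$-length is at most $n\sqrt\tau$.

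By Cauchy–Schwarz, $d_0(\tilde p,c(1))^2\le C\sqrt\tau$. So we can replace $c|_{[0,1]}$ by a path from $\psi\tilde p$ of $\mathcal L$-length at most $C_\psi\sqrt\tau$. This gives $\tilde\ell'(\tilde q,\tau)\le C_\psi$. Also $\tilde\ell'(\psi\tilde q,\tau)\le n/2$. By (2.2), $d_\tau(\tilde q,\psi\tilde q)\le C_\psi\sqrt\tau$.

A shortest path from $\tilde q$ to $\psi\tilde q$ projects to a loop through a point where $\ell\le n/2$. For large $\tau$, this loop lies in the simply connected image of $F_\tau$. Hence $\psi$ is the identity.

*Step 4: extension.* On a complete, simply connected, analytic Riemannian manifold, an isometry between connected open subsets extends uniquely to a global isometry [KN, Chapter VI]. So the $O(m+1)$-action on $U$ extends to an effective isometric action on $(M,g(0))$. It preserves every $g(t)$, because the isometry group does not depend on time.

The union of the principal orbits is dense, so it meets $U$. The principal orbit is therefore $O(m+1)/O(m)=S^m$. By the slice theorem and the last paragraph of Step 2, the metric is a warped product near each principal orbit. ∎

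## 8. Proof of Theorem B

Suppose first that $M$ is reducible. A nonflat factor is a simply connected $\kappa'$-solution of dimension $2$ or $3$. It is a round sphere [P, §11.3] or is rotationally symmetric [Br19, Br20]. We let $O(3)$ act on that factor.

If $M$ is irreducible, its holonomy is $U(2)$ or $SO(4)$. In the first case $M=\mathbb{CP}^2$. Indeed, by [CL], the simply connected Kähler $\kappa$-solutions of complex dimension two are $\mathbb{CP}^2$, $\mathbb{CP}^1\times\mathbb{CP}^1$ and $\mathbb C\times\mathbb{CP}^1$.

In the second case, the curvature operator is positive by Hamilton's strong maximum principle. So $M$ is diffeomorphic to $S^4$ [H86] or, by the soul theorem, to $\mathbb R^4$. By [MW] and [H86], each asymptotic soliton is a finite quotient of
$$
S^4,\quad\mathbb{CP}^2,\quad S^2\times S^2,\quad\mathbb R\times S^3\quad\text{or}\quad\mathbb R^2\times S^2.
$$
A compact asymptotic soliton is diffeomorphic to $M$, so it is the round $S^4$.

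Now consider an asymptotic soliton $(\mathbb R^k\times S^m)/\Gamma$ with $k\geq 1$. Its compact subsets embed smoothly in $S^4$, so it is orientable. The group $\Gamma$ preserves the potential, so it acts freely on $\{0\}\times S^m$. We show that $\Gamma$ is trivial.

If $m=2$ and $\Gamma\ne1$, then $\Gamma=\mathbb Z_2$. It acts antipodally on $S^2$ and, by orientability, as a reflection on $\mathbb R^2$. This gives an $\mathbb{RP}^2\subset S^4$ with a nowhere vanishing normal field. That is impossible, since by Whitney's theorem its normal Euler number is $2$ modulo $4$.

If $m=3$, orientability forces $\Gamma$ to act trivially on $\mathbb R$. So at suitable times $M$ contains arbitrarily long, almost cylindrical necks with cross-section $\Sigma=S^3/\Gamma$. Each cross-section separates $M$. We exclude $\Gamma\ne1$ by arguments modelled on [H97, Theorem C4.1] and [Br18, Appendix A].

*The case $M\cong\mathbb R^4$.* The distance from the soul $o$ has no critical points other than $o$. Choose $\Sigma$ far from $o$ and from the ends of the neck. Shortest geodesics from $\Sigma$ to $o$ start almost parallel to the axis, and all in the same direction. So the distance function has a gradient-like vector field which is transverse to $\Sigma$ and radial near $o$. Its flow defines a local diffeomorphism from $\Sigma$ to a small sphere about $o$. This is a covering of $S^3$, so $\Gamma=1$.

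*The case $M\cong S^4$.* Write $M=M_1\cup_\Sigma M_2$. The cylinder has positive isotropic curvature. So we can make the metric a product near $\Sigma$ while keeping the isotropic curvature positive. The double of $M_j$ then has positive isotropic curvature, so its second homotopy group vanishes [MM]. Hence its universal cover $X$ has $H_2(X)=0$.

Let $\Gamma_j$ be the kernel of $\Gamma\to\pi_1(M_j)$. The double retracts onto $M_j$, so a lift $\tilde\Sigma\subset X$ of $\Sigma$ is $S^3/\Gamma_j$. It separates $X$, and every loop in $\tilde\Sigma$ is null-homotopic on both sides. The Mayer–Vietoris sequence gives $H_1(\tilde\Sigma)=0$. Thus $\Gamma_j$ is perfect.

Suppose that some $\Gamma_j\ne1$. Then $\Gamma$ is not solvable. By the classification of spherical space forms, it is the binary icosahedral group times a cyclic group $\mathbb Z_q$, and $H_1(\Sigma)=\mathbb Z_q$. By Hantzsche's theorem, the torsion in $H_1$ of a closed hypersurface of $S^4$ has the form $A\oplus A$. So $q=1$, and $\Sigma$ is the Poincaré sphere. By Rokhlin's theorem, this does not embed smoothly in $S^4$.

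Hence $\Gamma_1=\Gamma_2=1$. So $\Gamma$ injects into $\pi_1(M_1)*_\Gamma\pi_1(M_2)=\pi_1(M)=1$.

We have shown that each asymptotic soliton is $S^4$, $\mathbb R\times S^3$ or $\mathbb R^2\times S^2$. Their Gaussian densities are $6e^{-2}$, $2\sqrt\pi\,e^{-3/2}$ and $2e^{-1}$. These numbers are distinct, so only one of the three occurs for a given base point. Theorem A now gives an $O(m+1)$-action with $m\ge2$. Its restriction to $O(3)$ has principal orbit $S^2$. ∎
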